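\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,dsfont,esint,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\one}{\mathds 1}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Crystallisation in optimal control]{Hexagonal crystallisation in optimal control theory: the total population size in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal sets of the planar problem ``maximise $\int\Theta_m$, where $-\mu\Delta\Theta_m=\Theta_m(m-\Theta_m)$, $\kappa\le m\le 1$ and $\fint m=m_0$'' when the background level $\kappa>0$ is small and $m_0$ is close to $\kappa$. An array of identical, nearly circular patches centred on a triangular lattice sustains a larger mean population than any other periodic distribution, whatever its period. Hence the optimal sets are exactly periodic on commensurate tori and rectangles of any size, and in an arbitrary domain they converge to this crystal around most points as $\mu\to0$. No assumption is made on the number, shape or position of the patches. The proof combines a sharp integral Keller--Osserman estimate, a reduction of the free boundary problem to a system of points with many-body interactions, and a crystallisation theorem for this system.
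\end{abstract}

\maketitle

\textbf{Keywords:} Bilinear optimal control, total population size, fragmentation, crystallisation, free boundaries.

\textbf{AMS-Subject Classification:} 49Q10, 35Q92, 35R35, 35B36, 52C15.

\part{Introduction}

\section{Main results}

\subsection{Scope of the paper and informal statement}
A population that disperses at rate $\mu>0$ in a habitat $\Omega$ with resources $m$ settles at the positive solution of
\begin{equation}\label{Eq:LDE}
-\mu\Delta\Theta_m=\Theta_m(m-\Theta_m)\text{ in }\Omega,\qquad \partial_\nu\Theta_m=0\text{ on }\partial\Omega .
\end{equation}
Lou \cite{Lou06,Lou08} asked which $m$ maximises $\int_\Omega\Theta_m$ under pointwise and integral constraints. Optimisers are bang-bang \cite{MNP}, and the perimeter of the optimal set blows up as $\mu\to0$ \cite{MRB,HK,MNP}. Ferreri, Mazari-Fouquer \& Prunier \cite{FMP} proved that in the plane this set is bounded by finitely many regular curves. Their stated motivation is to understand its geometry, and they note that a large perimeter does not tell a set that breaks into pieces from a set whose boundary oscillates.

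We identify the optimal set for planar habitats with a small positive background of resources, to which a small amount is added. It breaks into congruent, nearly circular patches, and their centres form a triangular lattice. This periodicity is exact: it holds at fixed values of the parameters, however many patches there are.

\subsection{Mathematical context and main results}
Let $\Omega$ be a flat two-dimensional torus, a rectangle or a smooth bounded planar domain. Given $0<\kappa<m_0<1$, we consider
\begin{equation}\label{Eq:P}\tag{$P_{\mathrm{constr}}$}
\max_{m\in\mathcal M(\Omega)}\fint_\Omega\Theta_m,\qquad \mathcal M(\Omega):=\Big\{\kappa\le m\le1\text{ a.e.},\ \fint_\Omega m=m_0\Big\}.
\end{equation}
Let $\A:=\mathbb Z(1,0)+\mathbb Z(\frac12,\frac{\sqrt3}2)$ be the triangular lattice.

\begin{theorem}[Crystallisation]\label{Th:Main}
There is $\kappa_0>0$ such that, for every $\kappa\in(0;\kappa_0)$, there is $\e_0>0$ with the following property. For every $m_0\in(\kappa;\kappa+\e_0)$ there are $R>0$ and a star-shaped $\mathscr C^1$ domain $F$, with the symmetries of the regular hexagon, such that for all $\mu>0$ the function
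\[m_\mu^{\mathrm{hex}}:=\kappa+(1-\kappa)\one_{E_\mu},\qquad E_\mu:=\sqrt{\mu/\kappa}\,(R\A+F),\]
has mean $m_0$ and the following holds.
\begin{enumerate}
\item \underline{Optimality:} let $\Lambda$ be the mean of $\Theta_{m_\mu^{\mathrm{hex}}}$, which does not depend on $\mu$. For every flat torus $\T$ and every $m\in\mathcal M(\T)$,
\[\fint_\T\Theta_m\le\Lambda .\]
\item \underline{Uniqueness:} equality holds if and only if the lift of $m$ to $\R^2$ is an isometric copy of $m_\mu^{\mathrm{hex}}$.
\item \underline{Shape of the patches:} as $m_0\to\kappa$, $R\to\infty$ and $F$ converges in $\mathscr C^1$ to a disc. The area of this disc is equivalent to $8\pi\kappa/|\log\kappa|$ as $\kappa\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimal sets in a given habitat]\label{Th:Domain}
Let $\kappa$ and $m_0$ be as in Theorem \ref{Th:Main}.
\begin{enumerate}
\item \underline{Commensurate habitats:} let $d:=R\sqrt{\mu/\kappa}$. Let $\Omega$ be the quotient of $\R^2$ by a sublattice of $d\A$, or a rectangle whose sides are integer multiples of $d/2$ and of $\sqrt3d/2$. Then every solution of \eqref{Eq:P} is the restriction of an isometric copy of $m_\mu^{\mathrm{hex}}$.
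\item \underline{Arbitrary habitats:} fix $\Omega$ and let $m_\mu^*$ solve \eqref{Eq:P}. As $\mu\to0$, $\fint_\Omega\Theta_{m^*_\mu}\to\Lambda$ and, for every $t>0$,
\[\fint_\Omega\ \inf_{T\text{ isometry}}\ \frac1\mu\int_{\Omega\cap\B(x;t\sqrt\mu)}\big|m_\mu^*-m_\mu^{\mathrm{hex}}\circ T\big|\ dx\longrightarrow0 .\]
\end{enumerate}
\end{theorem}

For example, on $\R^2/\A$ with $\mu=\kappa/(nR)^2$, every optimal set is a triangular lattice of $n^2$ congruent patches, for every $n\ge1$.

\subsubsection*{Reformulation as a penalised problem}
Take $\sqrt{\mu/\kappa}$ as the unit of length and write $\Theta=\kappa\theta$, $m=\kappa(1+h)$, $K:=\kappa^{-1}-1$. A \emph{control} is a measurable $h:\R^2\to[0;K]$, and its state solves
\begin{equation}\label{Eq:State}
-\Delta\theta_h=\theta_h(1+h-\theta_h),\qquad 1\le\theta_h\le1+K .
\end{equation}
The \emph{profit density} at price $c$ is $\theta_h-1-ch$. The \emph{critical price} is
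\[c_*:=\sup\Big\{\int(\theta_h-1)\Big/\int h\ :\ h\not\equiv0\text{ compactly supported}\Big\}.\]
It is finite, because integrating \eqref{Eq:State} gives $\int(\theta_h-1)\le\int h\theta_h$.

\begin{theorem}[Second formulation]\label{Th:Pen}
Let $K$ be large and let $c<c_*$ be close enough to $c_*$. There is a control $h^c=K\one_{R\A+F}$ that maximises the mean profit among all periodic controls, and it is the only one up to isometries. The domain $F$ is star-shaped, $\mathscr C^1$, and has the symmetries of the regular hexagon. The mean of $h^c$ is continuous in $c$. As $c\to c_*$, $R\to\infty$ and $F$ converges in $\mathscr C^1$ to the disc of Theorem \ref{Th:Critical} below.
\end{theorem}

\subsection{Main ideas of the proof}
\begin{enumerate}
\item \underline{The critical price.} We classify the locally optimal controls of the whole plane at $c=c_*$: they vanish or consist of one disc. This excludes stripes, chains and all other bound structures. The key is a bound on the population lost when a cluster of resources is deleted, with the sharp constant $8\pi$ and valid whatever the other resources are (Lemma \ref{Le:Removal}). It forces each cluster to saturate a Faber--Krahn inequality.
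\item \underline{From sets to points.} For $c$ slightly below $c_*$, optimal sets therefore consist of distant patches, whose shapes are determined by their centres. Two patches at distance $r$ help each other at order $r^{-1/2}e^{-r}$, while their populations compete at order $r^{1/2}e^{-r}$. Thus they repel.
\item \underline{Crystallisation of the points.} An inequality for Voronoi cells treats the repulsion between neighbours. The other interactions are smaller, but they involve arbitrarily many patches and cannot be dropped from an exact result. Their first-order part amounts to a change of the lattice spacing, and the rest is absorbed by the cell inequality.
\end{enumerate}

\subsection{Plan of the article}
These three steps occupy Parts \ref{Pa:Critical}, \ref{Pa:Reduction} and \ref{Pa:Crystal}. The main theorems are proved in Section \ref{Se:End}. A computation for discs is deferred to Appendix \ref{Ap:Radial}.

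\subsection{Notational conventions}
\begin{itemize}
\item $\B_r:=\B(0;r)$. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$.
\item ``Periodic'' means invariant under a lattice of rank two. A set is \emph{$S$-separated} if its points are at mutual distance at least $S$.
\item $J_n,I_n,K_n$ are the Bessel functions. Standard elliptic estimates are taken from \cite{GT}.
\item \emph{Interpolation} refers to the Landau--Kolmogorov inequality: if $|f|\le\e\le M$ and $|f^{(k)}|\le M$ on a unit interval, then $|f^{(j)}|\le C_k\e^{1-j/k}M^{j/k}$ for $j\le k$. In several variables we apply it along lines.
\end{itemize}

\section{References, comments and open problems}

\subsection{Bibliographical references and state of the art}
\subsubsection*{The total population size}
Most of the literature takes $\kappa=0$. Mazari \& Ruiz-Balet \cite{MRB} and Heo \& Kim \cite{HK} proved that the perimeter blows up. Mazari, Nadin \& Privat \cite{MNP} proved the bang-bang property and a lower bound of order $\mu^{-1/2}$. The closest result to ours is one-dimensional: Nadin \cite{Nadin} showed that the solutions of the penalised problem are periodic along a sequence of diffusivities. He cuts the interval at the critical points of $\Theta_m$ and repeats the best piece by reflection, an operation with no planar counterpart. A discrete model is treated in \cite{NLY}. The ratio $\int\Theta_m/\int m$ is at most $3$ in one dimension \cite{BHL} and is unbounded in higher dimensions \cite{IK}; the latter fact is the reason why $c_*$ is large. Nearly spherical optimal sets also occur for the principal eigenvalue at small volume \cite{FV}, where there is a single component.

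\subsubsection*{Crystallisation}
The triangular lattice is known to be optimal for packings and related problems \cite{FT}, for partitions \cite{Hales}, for a class of pair potentials \cite{Theil} and for a Wasserstein interaction \cite{BPT}; see the survey \cite{BL}. When the unknown is a set with competing interactions, known results include exact stripes \cite{DR}, equidistribution of the energy \cite{ACO} and asymptotic reduction to a problem for points \cite{GMS}. We know of no earlier proof of an exact two-dimensional lattice of droplets in a model of this kind.

\subsubsection*{Origin of the tools}
Integral Keller--Osserman estimates go back to Baras \& Pierre \cite{BP}. Our choice of centres is the doubling argument of \cite{PQS}. Combining a Pohozaev identity with an isoperimetric inequality to obtain symmetry is an idea found in \cite{Lions}. Part \ref{Pa:Reduction} is a Lyapunov--Schmidt reduction of the type used for multi-spike solutions \cite{GW,LNW}, where the link with packings already appears. Part \ref{Pa:Crystal} uses Fejes T\'oth's argument with Euler's formula \cite{FT} and Theil's idea of renormalising the nearest-neighbour interaction \cite{Theil}.

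\subsection{Further comments and open problems}
Our results do not cover $\kappa=0$. There the patches interact through a power law and no interaction dominates the others. The thresholds $\kappa_0$ and $\e_0$ come from compactness arguments and are not explicit. The smallness of $\kappa$ is used only to prove Theorem \ref{Th:Critical}, and it would be interesting to know whether this classification holds for all $\kappa\in(0;1)$.

\part{Optimal controls at the critical price}\label{Pa:Critical}

\section*{Plan of the part}
Section \ref{Se:GS} introduces ground states and states their classification. Section \ref{Se:Est} contains estimates valid for all controls. In Section \ref{Se:Drop} we decompose a ground state into droplets, and in Section \ref{Se:One} we show that there is only one droplet and that it is a disc.

\section{Ground states}\label{Se:GS}
\subsection{Preliminary results}
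The adjoint state $p_h$ is the bounded solution of $-\Delta p+(2\theta_h-1-h)p=1$, and $\eta_h:=\theta_hp_h$ is the switching function.

\begin{lemma}\label{Le:Basic}
The functions $\theta_h,p_h$ exist, are unique and satisfy $0<p_h\le\theta_h$. They depend continuously on $h$, from the weak-$*$ topology to $\mathscr C^{1,\gamma}_{\mathrm{loc}}$ for all $\gamma<1$. There are $C,\sigma>0$, depending on $K$, such that $\|\theta_h-\theta_{\tilde h}\|_{L^1}\le C\|h-\tilde h\|_{L^1}$ and
\begin{equation}\label{Eq:Local}
h=\tilde h\text{ in }\B(x;t)\quad\Longrightarrow\quad|\theta_h-\theta_{\tilde h}|(x)+|p_h-p_{\tilde h}|(x)\le Ce^{-\sigma t}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Basic}]
The constants $1$ and $1+K$ are a subsolution and a supersolution. For bounded $W\ge1$, set $\mathcal L_W:=-\Delta+\theta_h-1-h+W$. Then
\[\mathcal L_W(\theta_hz)=\theta_h\big(-\Delta z-2\n\log\theta_h\cdot\n z+Wz\big),\]
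and the drift is bounded. Hence $\mathcal L_W$ satisfies the maximum principle for bounded functions on any domain. Its inverse is bounded on $L^\infty$, and by symmetry on $L^1$. For small $\sigma$, $\theta_h\exp(\sigma\sqrt{1+|\cdot-x|^2})$ is a strict supersolution. All the claims now follow from elliptic regularity and the identities $\mathcal L_{\theta_{\tilde h}}(\theta_h-\theta_{\tilde h})=(h-\tilde h)\theta_{\tilde h}$, $\mathcal L_{\theta_h}p_h=1$ and $\mathcal L_{\theta_h}\theta_h=\theta_h^2\ge1$.
\end{proof}

\begin{definition}
A control $h$ is a \emph{ground state} at price $c$ if $\int(\theta_{\tilde h}-\theta_h)\le c\int(\tilde h-h)$ for every control $\tilde h$ such that $\tilde h-h$ has compact support.
\end{definition}

By Lemma \ref{Le:Basic}, this inequality extends to integrable $\tilde h-h$. The same lemma shows that a weak-$*$ limit of ground states at prices $c_k\to c$ is a ground state at price $c$. Ground states exist: take a limit of maximisers among controls supported in $\B_k$. The derivative of $\int\theta_h$ in a direction $\dot h$ is $\int\eta_h\dot h$, so a ground state satisfies
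\begin{equation}\label{Eq:EL}
h=K\text{ a.e. in }\{\eta_h>c\},\qquad h=0\text{ a.e. in }\{\eta_h<c\}.
\end{equation}

\subsection{Main result}
Let $\mathcal S$ be the space of $\varphi\in\mathscr C^{1,1/2}(\mathbb S^1)$ that are orthogonal to $\cos$ and $\sin$.

\begin{theorem}\label{Th:Critical}
For $K$ large, $c_*>1$ and there is $\rho_*>0$, with $\pi\rho_*^2K\sim8\pi/\log K$, such that:
\begin{enumerate}
\item \underline{Classification:} the non-zero ground states at price $c_*$ are the translates of $h_*:=K\one_{\B_{\rho_*}}$.
\item \underline{Transversality:} $\eta_*:=\eta_{h_*}$ satisfies $\eta_*>c_*$ for $r<\rho_*$, $\eta_*<c_*$ for $r>\rho_*$, and $\partial_r\eta_*(\rho_*)<0$.
\item \underline{Non-degeneracy:} let $\dot\eta[\varphi]$ be the derivative of the switching function when $\partial\B_{\rho_*}$ moves with normal velocity $\varphi$. Then $\mathcal T\varphi:=\partial_r\eta_*(\rho_*)\varphi+\dot\eta[\varphi]|_{\partial\B_{\rho_*}}$ is injective on $\mathcal S$.
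\end{enumerate}
\end{theorem}

In the rest of this part and in the appendix we change scale. Set $L:=\sqrt K$, $\tau:=L^{-2}$ and $b:=\tau h(\cdot/L)$, and replace $\theta,p$ with $\tau\theta(\cdot/L)$, $\tau^{-1}p(\cdot/L)$. Prices, total profits and the values of $\eta$ are unchanged, and
\[0\le b\le1,\quad-\Delta\theta=\theta(\tau+b-\theta),\quad-\Delta p+(2\theta-\tau-b)p=1,\quad\theta\ge\tau,\quad p\le L^4\theta .\]
We write $c=c_*=\lambda^2$ and $b(A):=\int_Ab$. \emph{Constants are now independent of $K$, and $o(1)$ refers to $K\to\infty$.} By Harnack's inequality, $|\n\log\theta|\le C$.

\section{Scale-invariant estimates}\label{Se:Est}

\begin{lemma}\label{Le:Removal}
Let $r\le L$, and let $\theta,\tilde\theta$ be the states of $b$ and of $\tilde b:=b\one_{\R^2\setminus\B_r}$. Then
\begin{equation}\label{Eq:Loss}
\int_{|x|>3r}(\theta-\tilde\theta)\le8\pi\log\frac Lr+C-\mathcal R,\qquad\mathcal R:=\frac1{16}\int_{3r<|x|<3L}\min(\tilde\theta,|x|^{-2}).
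\end{equation}
In particular, if $b$ is a ground state,
\begin{equation}\label{Eq:Removal}
c\,b(\B_r)+\mathcal R\le\int_{\B_{3r}}\theta+8\pi\log\frac Lr+C .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Removal}]
The operator $H:=-\Delta-\tau-\tilde b+\tilde\theta$ is non-negative, since $H\tilde\theta=0$. The function $u:=\theta-\tilde\theta\ge0$ solves $Hu=-\theta u$ outside $\B_r$. Testing with $u\phi^2$ gives
\begin{equation}\label{Eq:Cacc}
\int\theta u^2\phi^2\le\int u^2|\n\phi|^2\qquad\text{whenever }\phi=0\text{ on }\B_r .
\end{equation}
Take for $\phi$ the cube of a cut-off. Since $\theta\ge u$, H\"older's inequality yields $\int_{2t<|x|<4t}u^3\lesssim t^{-4}$ for $t\ge r$, and hence $\int_{2t<|x|<4t}u^2\lesssim t^{-2}$. Next take $\phi=e^{|x|/2L}$, cut off between the radii $2L$ and $3L$ and truncated at infinity. Since $\theta\ge L^{-2}$, we get $\int_{|x|>3L}u^2e^{|x|/L}\lesssim L^{-2}$, so that $\int_{|x|>3L}u\le C$.

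Finally take $\phi=|x|^2$ on $A:=\{3r<|x|<3L\}$, cut off at the radii $2r$ and $4L$. With $X:=|x|^2u$ and $Y:=|x|^2\tilde\theta$, \eqref{Eq:Cacc} becomes $\int_A(X+Y-4)X^2|x|^{-2}\le C$. For all $X,Y\ge0$,
\[16(4-X)+(X+Y-4)X^2=(X-4)^2(X+4)+YX^2\ge\min(Y,1).\]
Integrating against $|x|^{-2}$ on $A$ gives \eqref{Eq:Loss}.
\end{proof}

We measure the concentration of $b$ near $x$ by the \emph{critical radius}
\[\ell(x):=\sup\big\{r:\ -\Delta-b\ge0\text{ on }W^{1,2}_0(\B(x;r))\big\}\in[2;+\infty].\]

\begin{lemma}\label{Le:Upper}
Let $r\le L$. If $r\le\ell(x)$, then $\int_{\B(x;r/2)}\theta^k\lesssim r^{2-2k}$ for $k=1,2,3$. If $b(\B(x;r))=o(1/\log L)$, then $\theta(x)\lesssim r^{-2}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Upper}]
In the first case $\int\theta^3\phi^2\le\int\theta^2(|\n\phi|^2+\tau\phi^2)$ for $\phi$ supported in $\B(x;r)$, and we again take the cube of a cut-off. In the second case the Green potential of $b$ in $\B(x;r)$ is uniformly $o(1)$. A Neumann series then gives $\omega$ with $-\Delta\omega=b\omega$ and $1\le\omega\le2$. Thus $r\le\ell(x)$, and $\theta/\omega$ is a subsolution for $-\operatorname{div}(\omega^2\n\cdot)-\tau\omega^2$. The local boundedness estimate concludes.
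\end{proof}

Assume that $\ell:=\ell(x)<\infty$. Let $a:=b(\B(x;\ell))$ and $\varpi:=a^{-1}b\one_{\B(x;\ell)}dy$. Let $\varphi>0$ solve $-\Delta\varphi=b\varphi$ in $W_0^{1,2}(\B(x;\ell))$, with $\int\varphi^2d\varpi=1$. Set $\bar\varphi:=\int\varphi\,d\varpi\le1$ and $\nu:=\varphi\varpi/\bar\varphi$.

\begin{lemma}\label{Le:Lower}
In $\B(x;2\ell)$ we have $\theta(y)\gtrsim\ell^{-2}\int\log\frac{6\ell}{|y-y'|}\,d\nu(y')$. Moreover there is $\sigma_0>0$ such that, with $r=|y-x|$,
\begin{equation}\label{Eq:Lower}
\theta(y)\ge\frac4{r^2}\Big(1-(1-\sigma_0)\Big(\frac\ell r\Big)^{\sigma_0/2}\Big)\ \text{ if }r\ge\ell,\qquad\theta(y)\ge\frac{7}{2(r^2+C\ell^2)}\ \text{ in }\R^2 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Lower}]
We use only $-\Delta\theta\ge\theta(b-\theta)$ and $b\ge0$, so we may rescale to $x=0$, $\ell=1$. Let $G_t$ be the Green operator of $\B_t$ and let $\Phi:=G_3\nu$. We have $\nu=bG_1\nu$, $\|\Phi\|_{L^4}\le C$, and $\Phi\ge G_1\nu+c_0$ on $\B_2$ for an absolute $c_0>0$. For a small absolute $\delta$, the function $\Psi:=\Phi-\delta G_3(\Phi^2)$ is therefore at least $\max(G_1\nu,\Phi/2)$ on $\B_2$. It satisfies $-\Delta\Psi\le b\Psi-\delta\Psi^2$ where it is positive. So $\delta\Psi_+$ is a compactly supported subsolution and $\theta\ge\delta\Psi_+$, which is the first claim.

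A function $X(\log r)r^{-2}$ satisfies $\Delta u\ge u^2$ if $X''-4X'+4X\ge X^2$. This holds for $X(t)=4-4(1-\sigma_0)e^{-\sigma_0t/2}$ and $t\ge0$. For small $\sigma_0$, comparison outside $\B_1$ gives the first bound in \eqref{Eq:Lower}. The second follows from the two previous bounds.
\end{proof}

\begin{lemma}\label{Le:FK}
Set $\mathcal D:=\log(\ell/\sqrt a)-2\pi/a$ and $\mathcal D_0:=\lambda-\frac12\log\lambda-\log L$. Then
\begin{equation}\label{Eq:FK}
\mathcal D+C\ge(1-\bar\varphi^2)\log\frac{2\ell}{\sqrt a}+\bar\varphi^2\iint\log_+\frac{|y-y'|}{\sqrt a}\,d\nu\,d\nu\ge0 .
\end{equation}
Furthermore, $\lambda\to\infty$ and $\mathcal D_0\ge-C$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:FK}]
The Green function of $\B(x;\ell)$ is at most $\frac1{2\pi}\log\frac{2\ell}{|y-y'|}$. Hence
\[\frac{2\pi}a\le\iint\Big(\log\frac{2\ell}{\sqrt a}+\log_+\frac{\sqrt a}{|y-y'|}-\log_+\frac{|y-y'|}{\sqrt a}\Big)\varphi(y)\varphi(y')\,d\varpi\,d\varpi .\]
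Since $b\le1$, Schur's test bounds the contribution of the middle term by $\pi/2$. This proves \eqref{Eq:FK}.

Now take a disc of any area $a$. Its capacitary potential, used as a test function, shows that $\ell\le\sqrt{a/\pi}\,e^{2\pi/a}$ at its centre. By the definition of $c_*$ and \eqref{Eq:Lower},
\[ca\ge\int_{\B_L}(\theta-\tau)\ge8\pi\log L-\frac{16\pi^2}a-4\pi\log a-C .\]
The choice $a=1$ gives $\lambda\to\infty$, and $a=4\pi/\lambda$ gives $\mathcal D_0\ge-C$.
\end{proof}

\section{Decomposition into droplets}\label{Se:Drop}

\begin{proposition}\label{Pr:Drop}
There is $\e_1>0$ such that, for $K$ large and $R_1:=\e_1L$, every ground state at price $c_*$ is the indicator of $E:=\{\eta>c\}$, and $\overline E=\{\eta\ge c\}$. Let $F$ be a component of $E$, with barycentre $z$ and area $\pi\rho^2$, and let $r=|\cdot-z|$. There is $\ell$ such that:
\begin{enumerate}
\item $\pi\rho^2\sim4\pi/\lambda$, $\log\ell\sim\lambda/2$ and $\log L\sim\lambda$.
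\item $E\cap\B(z;R_1)=F$, and $(F-z)/\rho$ is $o(1)$-close to $\B_1$ in $\mathscr C^1$. Moreover $\partial_r\eta\sim-c\rho$ where $r\sim\rho$.
\item In $\B(z;R_1)$, $\theta\lesssim\min(\lambda\ell^{-2},r^{-2})$ and $p\lesssim\lambda\ell^2+r^2$. Also $\theta(z)\asymp\lambda\ell^{-2}$ and $p(z)\asymp\lambda\ell^2$.
\item The state of any control larger than $\one_F$ is at least $\frac72(r^2+C\ell^2)^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Pr:Drop}]
Fix $\e\in(0;1)$ and suppose that $\ell(y)\ge\e L$. By Lemma \ref{Le:Upper} and \eqref{Eq:Removal}, $b(\B(y;\e L/6))\le C_\e/c=o(1/\log L)$. Hence $\theta(y)\le C_\e L^{-2}$ and $\eta(y)\le L^4\theta(y)^2\le C_\e$. It follows that $\ell(\cdot)=o(L)$ on $\{\eta\ge c\}$.

Call $x$ a \emph{centre} if $\ell(x)\le L$ and $\ell(\cdot)\ge\ell(x)/2$ on $\B(x;4\ell(x))$. Start from $y$ with $\ell(y)\le L$ and move repeatedly to a point that violates this condition. As $\ell(\cdot)\ge2$, the process stops at a centre within distance $8\ell(y)$. So every point of $\{\eta\ge c\}$ is within $o(L)$ of a centre. It suffices to describe the ground state near a centre $x$. We use the notation introduced before Lemma \ref{Le:Lower}.

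\emph{Step 1: the inequalities are saturated.} Lemma \ref{Le:Upper} and a covering give
\begin{equation}\label{Eq:Core}
\int_{\B(x;4\ell)}\theta^k\lesssim\ell^{2-2k}\qquad(k=1,2).
\end{equation}
So \eqref{Eq:Removal}, applied to $\B(x;\ell)$, reads $ca+\mathcal R\le8\pi\log(L/\ell)+C$. Writing $a=4\pi s/\lambda$, we also have the identity
\[ca-8\pi\log\frac L\ell=4\pi\lambda\Big(s+\frac1s-2\Big)+4\pi\log(4\pi s)+8\pi(\mathcal D+\mathcal D_0).\]
By Lemma \ref{Le:FK}, this forces $s=1+O(\lambda^{-1/2})$, and $\mathcal D$, $\mathcal D_0$, $\mathcal R$ and $ca-8\pi\log(L/\ell)$ are all bounded. In particular $\log\ell\sim\lambda/2$ and $\log L\sim\lambda$.

Let $\tilde\ell\ge\ell$ be the critical radius at $x$ once the resources in $\B(x;\ell)$ are deleted. If $\tilde\ell\le L$, then \eqref{Eq:Lower} gives $\mathcal R\gtrsim\log(L/\tilde\ell)$. Hence $\tilde\ell\ge24R_1$ for a suitable $\e_1\le1/24$. Lemma \ref{Le:Upper} for $\tilde\theta$, together with \eqref{Eq:Loss} and \eqref{Eq:Core}, gives $\int_{\B(x;12R_1)}\theta\le ca+C$. We apply \eqref{Eq:Removal} to $\B(x;4R_1)$ and obtain
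\[b\big(\B(x;4R_1)\big)\le a+C/c .\]
Next, \eqref{Eq:FK} shows that $\bar\varphi\to1$, so $\nu-\varpi\to0$ in total variation. It also provides a point of $\B(x;\ell)$, which we take as the origin, such that $\int\log_+(|y|/\sqrt a)\,d\nu\le C$. Consequently
\begin{equation}\label{Eq:Tight}
b\big(\B_{3R_1}\setminus\B_{t\sqrt a}\big)\le a\Big(\frac C{\log t}+o(1)\Big)\qquad(t\ge2).
\end{equation}
In particular $\nu(\B_1)\to1$, and $b_1:=b\one_{\B_{3R_1}\setminus\B_1}$ has mass $o(1/\lambda)$. Therefore
\begin{equation}\label{Eq:Kato}
\sup_{y\in\B_{3R_1}}\int b_1(y')\log\frac{L}{|y-y'|}\,dy'=o(1).
\end{equation}

\emph{Step 2: bounds on $\theta$.} Lemmas \ref{Le:Upper} and \ref{Le:Lower} give $\theta\ge\frac72(|y|^2+C\ell^2)^{-1}$ and
\[\theta(y)\lesssim|y|^{-2}\ \text{ for }2\le|y|\le2R_1,\qquad\theta(y)\gtrsim\ell^{-2}\log\frac{6\ell}{1+|y|}\ \text{ in }\B_\ell .\]
Testing the equation with a cut-off and using \eqref{Eq:Core}, we get $\int_{\B_{2\ell}}b\theta\lesssim\ell^{-2}$. As $-\Delta\theta\le b\theta$,
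\[\theta(y)\le C\ell^{-2}+\frac1{2\pi}\int_{\B_{2\ell}}b\theta\,\log\frac{4\ell}{|y-y'|}\,dy'\qquad\text{in }\B_{2\ell}.\]
Since $\int_{\B_{2\ell}}b\log_+(1/|y-y'|)\,dy'=o(1)$, this gives $\sup_{\B_{2\ell}}\theta\lesssim\lambda\ell^{-2}$. Using \eqref{Eq:Kato}, it then gives, for each fixed $\e>0$,
\[\theta(y)\le(C\e+o(1))\lambda\ell^{-2}\qquad\text{for }\ell^{1-\e}\le|y|\le\ell .\]

\emph{Step 3: bound on $p$.} By \eqref{Eq:EL}, $\eta\le c$ somewhere in $\B_2$. Harnack's inequality then gives $p\lesssim\lambda\ell^2$ on $\overline{\B_2}$. On $\partial\B_{2R_1}$ we have $p\le L^4\theta\lesssim L^2$. In the annulus $A$ between these two circles, $\Psi:=\lambda\ell^2+|y|^2$ satisfies $(-\Delta+2\theta-\tau)\Psi\ge1$. Let $\mathcal G$ be the Green function of this operator in $A$. Then
\[p\le C\Psi+\int_A\mathcal G(\cdot,y')\,b_1p\,dy',\qquad\mathcal G(y,y')\le\log\frac L{|y-y'|}.\]
If $|y|\ge|y'|/2$, then $\Psi(y')\le4\Psi(y)$. Otherwise the maximum principle in $A\cap\B_{|y'|/2}$ gives $\mathcal G(y,y')\lesssim\lambda\Psi(y)/\Psi(y')$. By \eqref{Eq:Kato} and $\int b_1=o(1/\lambda)$, we obtain $\sup_Ap/\Psi\le C+o(1)\sup_Ap/\Psi$. Thus $p\lesssim\Psi$.

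With Step 2, $\eta\le(C\e+o(1))\lambda^2$ for $\ell^{1-\e}\le|y|\le2R_1$. We fix $\e$ so that $\eta<c$ in this region.

\emph{Step 4: the shape.} Let $\varrho:=\ell^{1-\e/2}$. In $\B_\varrho$ we have $\theta\asymp\theta(0)\asymp\lambda\ell^{-2}$, and $q:=p/\theta\lesssim\ell^4$ solves $\operatorname{div}(\theta^2\n q)=\theta(\eta-1)$. After division by $\theta(0)^2\ell^4$, this equation is uniformly elliptic and its right-hand side is $O(\lambda\ell^{-2})=o(\varrho^{-2})$. Moreover $q\gtrsim\ell^4$ at the points where $\eta\ge c$. The De Giorgi--Nash estimate gives $q/q(0)=1+O(\ell^{-\gamma})$ in $\B_{\ell^{1-\e}}$ for some $\gamma>0$. By Schauder estimates, the same holds in $\mathscr C^1(\B_1)$.

In $\B_\varrho$, write $\theta=\frac1{2\pi}\int_{\B_\varrho}b\theta\log\frac\varrho{|\cdot-y'|}\,dy'+g$. Then $|g|\lesssim\theta(0)$ and $|\Delta g|\lesssim\theta(0)^2$, so $|\n g|\lesssim\theta(0)/\varrho$ in $\B_{\varrho/2}$. Set
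\[\rho:=\sqrt{a/\pi},\qquad f:=\frac{(b\theta\one_{\B_\varrho})(\rho\,\cdot)}{\theta(0)},\qquad N:=-\frac1{2\pi}\log|\cdot|*f .\]
Since $\eta=\theta^2q$, we have shown that
\begin{equation}\label{Eq:Exp}
\sqrt{\eta(\rho y)/\eta(0)}=1+\rho^2\big(N(y)-N(0)+o(1)\big),
\end{equation}
uniformly for $|\rho y|\le\ell^{1-\e}$, and in $\mathscr C^1$ on bounded sets.

We have $0\le f\le C$. By \eqref{Eq:Tight}, $\int f\to\pi$, and there is a fixed $t\ge2$ with $\int_{\B_t}f\ge2$ and $\int_{\R^2\setminus\B_t}f\le1$. Choose $y_0\in\B_2$ with $\eta(\rho y_0)\le c$. If $|y|\ge4t$, then $\log\frac{|y_0-y'|}{|y-y'|}$ is at most $\log\frac{4t}{|y|}$ for $y'\in\B_t$, and at most $\log(3|y|)+\log_+\frac1{|y-y'|}$ for all $y'$. Hence $2\pi(N(y)-N(y_0))\le C-\log|y|$. By \eqref{Eq:Exp}, $\{\eta\ge c\}\cap\B_{2R_1}\subset\B_{C\rho}$.

Along a subsequence, $f\rightharpoonup f_\infty$ and $N\to N_\infty$ in $\mathscr C^1_{\mathrm{loc}}$. By \eqref{Eq:EL} and \eqref{Eq:Exp}, there is a level $k$ such that $f_\infty=1$ on $O:=\{N_\infty>k\}$ and $f_\infty=0$ on $\{N_\infty<k\}$. Also $f_\infty=-\Delta N_\infty=0$ a.e. on $\{N_\infty=k\}$. So $|O|=\pi$ and $N_\infty-k$ is the torsion function of $O$. Furthermore,
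\[2\int_O(N_\infty-k)=-\int_Oy\cdot\n N_\infty=\frac1{2\pi}\iint_{O\times O}\frac{y\cdot(y-y')}{|y-y'|^2}=\frac{|O|^2}{4\pi}.\]
Saint-Venant's inequality states that the integral of the torsion function of an open set $O$ is at most $|O|^2/8\pi$, with equality only for discs up to null sets (see \cite{BDV}). Hence $N_\infty$ is the potential of a unit disc, and its normal derivative on the circle is $-1/2$. Now \eqref{Eq:Exp} and the implicit function theorem give (2). Points (1) and (3) were proved above. Point (4) follows from \eqref{Eq:Lower}, because $b\le\one_F$ in $\B(x;\ell)$.
\end{proof}

\section{Proof of Theorem \ref{Th:Critical}}\label{Se:One}

\subsection{There is at most one droplet}
Let $b=b_1+b_2$ be a sum of two controls. Denote their states by $\tau+v_1$ and $\tau+v_2$, and set $\bar\theta:=\tau+v_1+v_2$. A direct computation gives
\begin{equation}\label{Eq:Inter}
\hat{\mathcal L}(\theta-\bar\theta)=b_1v_2+b_2v_1-2v_1v_2,\qquad\hat{\mathcal L}:=-\Delta+\theta+\bar\theta-\tau-b .
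\end{equation}

\begin{lemma}\label{Le:Single}
For $K$ large, the set $E$ of Proposition \ref{Pr:Drop} has at most one component.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Single}]
Suppose that $E$ has several components $F_i$, with barycentres $z_i$. Take $b_1=\one_{F_1}$. Optimality and the definition of $c_*$ give $\int(\theta-\tau-v_2)\ge c_*|F_1|\ge\int v_1$. With $\hat p:=\hat{\mathcal L}^{-1}1>0$, this means that
\begin{equation}\label{Eq:Binding}
\int\hat p\,(b_1v_2+b_2v_1-2v_1v_2)\ge0 .
\end{equation}
Since $\hat{\mathcal L}\theta=\theta\bar\theta$, we have $\hat p\le L^4\theta$. Near each $z_i$, both $\theta$ and $\bar\theta$ satisfy Proposition \ref{Pr:Drop} (4). For a large constant $M$, it follows that
\[\hat{\mathcal L}\big(r^2+M\ell_i^4\theta\big)=-4+(\theta+\bar\theta-\tau-b)r^2+M\ell_i^4\theta\bar\theta\ge1\qquad\text{in }\B(z_i;R_1).\]
Thus $\hat p\lesssim r^2+\ell_i^4\theta$ in this ball, and $\int_{F_i}\hat p\lesssim\ell_i^2=o(L^2)$.

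The annuli $A_i:=\{R_1/8<|x-z_i|<R_1/4\}$ are disjoint. Near $A_i$ we have $\bar\theta\le2\theta\lesssim L^{-2}$, so that $\hat p\gtrsim L^2$ on $A_i$. On $A_1$ we also have $v_1\gtrsim L^{-2}$ by (4). In $\B(z_1;R_1/2)$, $v_2$ solves $\Delta v_2=(\tau+v_2)v_2$, with $v_2\lesssim L^{-2}$ by Lemma \ref{Le:Upper}. Harnack's inequality gives $v_2\asymp v_2(z_1)>0$ on $F_1\cup A_1$. Therefore $\int_{F_1}\hat pv_2=o(1)\int_{A_1}\hat pv_1v_2$. In the same way, $\int_{F_i}\hat pv_1=o(1)\int_{A_i}\hat pv_1v_2$ uniformly in $i\ne1$. Summing contradicts \eqref{Eq:Binding}.
\end{proof}

\subsection{The droplet is a non-degenerate disc}

\begin{lemma}\label{Le:Disc}
For $K$ large, a non-zero ground state at price $c_*$ is the indicator of a disc. For this disc, $\mathcal T$ is injective on the elements of $\mathcal S$ with zero mean.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Disc}]
Let $b=\one_F$ have barycentre $0$. Suppose that, along a sequence $K\to\infty$, some rotation $\tilde F$ of $F$ differs from $F$. Write the two boundaries as radial graphs $\mathsf r$ and $\tilde{\mathsf r}$, and set $\psi:=\rho(\tilde{\mathsf r}-\mathsf r)$ and $\varsigma:=\tilde b-b$. The functions $f:=\tilde\theta-\theta$ and $g:=\tilde p-p$ decay exponentially and have zero mean on every circle centred at $0$. They solve
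\[(-\Delta+\theta+\tilde\theta-\tau-\tilde b)f=\theta\varsigma,\qquad(-\Delta+2\tilde\theta-\tau-\tilde b)g=p\varsigma-2pf .\]
Since $\eta=c$ on $\partial F$ and $\tilde\eta=c$ on $\partial\tilde F$, Proposition \ref{Pr:Drop} (2) gives
\begin{equation}\label{Eq:Trace}
\psi=(1+o(1))\frac f{\theta(0)}+(1+o(1))\frac g{p(0)}\qquad\text{on }\partial\tilde F .
\end{equation}
Divide $f,g,\varsigma,\psi$ by the same constant, so that $\|\psi\|_{L^2(\mathbb S^1)}=1$.

A function $u$ with zero circular means satisfies $\|u/r\|_2\le\|\n u\|_2$. By the one-dimensional Sobolev inequality along rays, it also satisfies $\int|\varsigma u|\lesssim\|\n u\|_2$. Let $\omega:=(1+r)^{1/2}(1+r/M\ell)^{3/2}$, with $M$ a large constant. By Proposition \ref{Pr:Drop} (4),
\[|\n\log\omega|^2+\tilde b\le\frac3{4r^2}+\frac{27}{8(r+M\ell)^2}+\frac{4\rho^2}{r^2}\le\frac7{8r^2}+\tilde\theta .\]
We test the two equations with $\omega^2f$ and $\omega^{-2}g$ and obtain
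\[\|\n(\omega f)\|_2\lesssim\theta(0),\qquad\|\n(g/\omega)\|_2\lesssim p(0)+\theta(0)\sup\frac{r^2p}{\omega^2}.\]
Outside $\B_{R_1}$, Lemma \ref{Le:Upper} gives $p\le L^4\theta\lesssim L^2$. So $p\lesssim\lambda\ell^2+r^2$ everywhere, and the last term is $O(\lambda^2\ell)=o(p(0))$.

Along a subsequence, $\psi\rightharpoonup\psi_\infty$. Both $f(\rho\,\cdot)/\theta(0)$ and $g(\rho\,\cdot)/p(0)$ then converge weakly in $W^{1,2}_{\mathrm{loc}}$ to the solution $u$ of $-\Delta u=\psi_\infty\,d\mathscr H^1\llcorner\mathbb S^1$ that has finite energy and zero circular means. By \eqref{Eq:Trace} and the compactness of traces, $\|\psi_\infty\|_2=1$ and $\psi_\infty=2u$ on $\mathbb S^1$. Thus $\psi_\infty$ has zero mean and its Fourier coefficients satisfy $\hat\psi_\infty(k)=\hat\psi_\infty(k)/|k|$. The modes $k=\pm1$ vanish, because $F$ and $\tilde F$ both have barycentre $0$. Hence $\psi_\infty=0$, a contradiction.

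If $\mathcal T\varphi=0$ for some $\varphi\in\mathcal S\setminus\{0\}$ with zero mean, the same argument applies. One takes $\tilde F=F$, $\psi=\rho\varphi$ and $\varsigma=\varphi\,d\mathscr H^1\llcorner\partial F$, and $f,g$ are the derivatives of $\theta,p$.
\end{proof}

Let $j(a):=\int(\theta-\tau)$ for the disc of area $a$. The next lemma is proved in Appendix \ref{Ap:Radial}.

\begin{lemma}\label{Le:Radial}
If $\log L\sim\lambda$, then $j''<0$ on $[3\pi/\lambda;5\pi/\lambda]$ for $K$ large.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Th:Critical}]
A ground state at a price $c_k<c_*$ is non-zero, so after a translation $\eta(0)\ge c_k$. Letting $c_k\to c_*$ gives a ground state at price $c_*$ with $\eta(0)\ge c_*>1$. It is non-zero, since $\eta\equiv1$ for the zero control.

Any non-zero ground state at price $c_*$ is a disc of area $a\sim4\pi/\lambda\sim8\pi/\log K$. Comparison with the zero control gives $j(a)\ge c_*a$, while $j(a')\le c_*a'$ for all $a'$. By Lemma \ref{Le:Radial}, $a$ is unique. This proves (1), and (2) is contained in Proposition \ref{Pr:Drop}. The operator $\mathcal T$ commutes with rotations. As $j'(a)$ is the boundary value of $\eta$, $\mathcal T1$ is a positive multiple of $j''(a)\ne0$. With Lemma \ref{Le:Disc}, this proves (3).
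\end{proof}

\part{From optimal sets to configurations of points}\label{Pa:Reduction}

\section*{Plan of the part}
In Section \ref{Se:Red} we describe ground states near the critical price by their centres. In Section \ref{Se:Pair} we compute the interaction of two patches. We return to the scaling \eqref{Eq:State}. \emph{From now on $K$ is fixed and constants may depend on $K$, but not on $c$.}

\section{The reduction}\label{Se:Red}
\subsection{Main result}
Fix a smooth radial $\chi\ge0$, supported in $\B_1$, with $\int\chi=1$. For small $\varphi\in\mathcal S$, let $F_\varphi:=\{r<\rho_*+\varphi(\vartheta)\}$ in polar coordinates.

\begin{theorem}\label{Th:Red}
There are $S_0,\delta,\sigma>0$ such that, for $c$ close to $c_*$, each $S$-separated set $Z\subset\R^2$ with $S\ge S_0$ determines a control $h_Z=K\sum_{z\in Z}\one_{z+F_{\varphi_z}}$. This construction commutes with isometries, and $\varphi_z\to0$ uniformly as $S\to\infty$ and $c\to c_*$. With $g_Z:=\chi*(\theta_{h_Z}-1-ch_Z)$, the following holds.
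\begin{enumerate}
\item \underline{Ground states:} every ground state at price $c$ is some $h_Z$, with $Z$ periodic if the ground state is. The separation of $Z$ tends to infinity, uniformly, as $c\to c_*$.
\item \underline{Smoothness:} $\varphi_z$ and $g_Z(x)$ are smooth functions of $c$, of $x$ and of $\ell^\infty$ displacements of $Z$. Their derivatives of each order are uniformly bounded.
\item \underline{Expansion:} set $g_z:=g_{\{z\}}$ and $g_{zz'}:=g_{\{z,z'\}}-g_z-g_{z'}$. Then
\begin{equation}\label{Eq:Cluster}
g_Z=\sum_zg_z+\sum_{\{z,z'\}}g_{zz'}+e_Z,\qquad|e_Z|\lesssim e^{-(1+\delta)S}.
\end{equation}
\item \underline{Locality:} if $Z=Z'$ in $\B(x;t)$, then the values of $g$ and $e$ at $x$, and the shapes of the patches near $x$, differ by $O(e^{-\sigma t})$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{Th:Red}}
\emph{Step 1: the equations.} With $v:=\theta-1$ and $w:=p-1$, we solve
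\[-\Delta v+v+v^2=h(1+v),\qquad-\Delta w+w=(h-2v)(1+w),\qquad\Pi\big[(\eta-c)|_{z+\partial F_{\varphi_z}}\big]=0\quad(z\in Z).\]
Here the trace is parametrised by the angle, and $\Pi$ removes the modes $\pm1$. Let $\chi_*$ be a cut-off supported in $(\rho_*/2;2\rho_*)$ and equal to $1$ near $\rho_*$. Around each $z$, we pull the equations back by the diffeomorphism $(r,\vartheta)\mapsto(r+\chi_*(r)\varphi_z(\vartheta),\vartheta)$. They become equations in divergence form, with fixed discs and with coefficients that are analytic in $(\varphi_z,\varphi_z')$. We write them $\mathcal F_Z(U)=0$, where $U=(v,w,(\varphi_z)_z)$ and
\[\mathcal F_Z:\ \mathscr C_b^{1,1/2}(\R^2)^2\times\ell^\infty(Z;\mathcal S)\longrightarrow\big(L^\infty+\operatorname{div}\mathscr C_b^{0,1/2}\big)^2\times\ell^\infty(Z;\mathcal S).\]
For small shapes, this map is local and smooth, with bounds independent of $Z$. Away from the discs $\B(z;2\rho_*)$, it equals $\mathcal F_\emptyset$, which is the sum of a linear and a quadratic map. We denote by $|U|_x$ the norm of $U$ localised to $\B(x;1+4\rho_*)$.

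\emph{Step 2: one patch.} Consider the differential of $\mathcal F_{\{0\}}$ at the solution given by $h_*$. Its $(v,w)$ block is triangular, and it is invertible by Lemma \ref{Le:Basic} and Schauder estimates. Eliminating this block leaves the operator $\mathcal T$ on $\mathcal S$. The derivatives of $\theta$ and $p$ are single-layer potentials, with density proportional to $\varphi$, plus functions in $W^{2,q}_{\mathrm{loc}}$ for all $q<\infty$. So $\varphi\mapsto\dot\eta[\varphi]|_{\partial\B_{\rho_*}}$ is compact on $\mathcal S$. By Theorem \ref{Th:Critical} and the Fredholm alternative, $\mathcal T$ is invertible.

The implicit function theorem gives a solution $U_z$ for $Z=\{z\}$ and $c$ close to $c_*$. It is radial by uniqueness, so that $\eta=c$ on its circle. By the maximum principle, $|U_z|_x\le C_\beta e^{-\beta|x-z|}$ for every $\beta<1$.

\emph{Step 3: any number of patches.} Let $A_z:=D\mathcal F_{\{z\}}(U_z)$ and $A_\emptyset:=D\mathcal F_\emptyset(0)$. Both are invertible. Choose a partition of unity $\chi_\emptyset+\sum_z\chi_z=1$, where $\chi_z=1$ on $\B(z;S/8)$ and $\chi_z=0$ outside $\B(z;S/4)$. Choose slightly wider cut-offs $\tilde\chi_i$ equal to $1$ on the support of $\chi_i$, all varying at scale $S$. Up to errors of norm $O(1/S)$, the operators $\sum\tilde\chi_iA_i^{-1}\chi_i$ and $\sum\chi_iA_i^{-1}\tilde\chi_i$ are a right and a left inverse of $D\mathcal F_Z(\sum U_z)$. So this differential is uniformly invertible for $S\ge S_0$. Since $\mathcal F_Z(\sum U_z)=O(e^{-\beta S})$, there is a unique solution $U_Z$ in a ball of fixed radius around $\sum U_z$. This defines $h_Z$, and equivariance follows from uniqueness. Small displacements of the centres can be absorbed in the diffeomorphism, so the implicit function theorem also gives (2).

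\emph{Step 4: proof of (1).} Take ground states at prices $c_k\to c_*$, translated arbitrarily. By Lemma \ref{Le:Basic} and Theorem \ref{Th:Critical} (1), along a subsequence their states and adjoint states converge in $\mathscr C^{1,\gamma}_{\mathrm{loc}}$, for all $\gamma<1$, to those of $0$ or of a translate of $h_*$. By \eqref{Eq:EL} and Theorem \ref{Th:Critical} (2), a ground state at a price close to $c_*$ thus consists of distant patches, each close to $\B_{\rho_*}$ in $\mathscr C^{1,3/4}$. Moving the origin of polar coordinates by a small vector $\xi$ changes the first Fourier mode of the radial graph by $-\xi$, up to a small error. By Brouwer's theorem, we can therefore choose the centres so that $\varphi_z\in\mathcal S$. We do so periodically if the ground state is periodic. The resulting $U$ is uniformly close to $\sum U_z$ and solves $\mathcal F_Z(U)=0$. Hence $U=U_Z$.

\emph{Step 5: proof of (3) and (4).} Let $d$ be a $2$-Lipschitz function. Up to a bounded change, we may take it smooth and constant on each $\B(z;2\rho_*)$. Conjugation by $e^{\sigma d}$ then changes the differentials of $\mathcal F_Z$ by $O(\sigma)$. For a small fixed $\sigma$, and for $U,U'$ in the ball of Step 3, we deduce
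\begin{equation}\label{Eq:Weighted}
\sup_xe^{\sigma d(x)}|U-U'|_x\lesssim\sup_xe^{\sigma d(x)}|\mathcal F_Z(U)-\mathcal F_Z(U')|_x .
\end{equation}
Unbounded $d$ are handled by truncation. If $Z=Z'$ in $\B(x;t)$, take for $U'$ the function $U_{Z'}$ glued to $U_Z$ near $\partial\B(x;t)$. This gives $|U_Z-U_{Z'}|_x\lesssim e^{-\sigma t}$.

Fix $\beta:=1-\sigma/4$. The residual of $U_z+U_{z'}$ at $x$ is $O(e^{-\beta(|x-z|+|x-z'|)})$. By \eqref{Eq:Weighted}, $U_{zz'}:=U_{\{z,z'\}}-U_z-U_{z'}$ satisfies
\begin{equation}\label{Eq:Two}
|U_{zz'}|_x+|g_{zz'}(x)|\lesssim\exp\big(-(\beta-\sigma)|z-z'|-\sigma(|x-z|+|x-z'|)\big).
\end{equation}
These bounds imply (4), with a smaller exponent.

We claim that $\bar U:=\sum U_z+\sum U_{zz'}$ has residual $O(e^{-(\beta+\sigma/2)S})$. Away from the patches, the residual is the sum of the products $U_{zz'}U_{z''}$ and $U_{zz'}U_{z''z'''}$ that involve at least three distinct centres. The distances from any point to three distinct centres add up to at least $3S/2$, so the claim follows there from \eqref{Eq:Two}. Near a centre $z$, we have
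\[\bar U=U_z+\sum_{z'\ne z}\big(U_{\{z,z'\}}-U_z\big)+O\big(e^{-(\beta+\sigma)S}\big).\]
The terms of the sum have total size $O(e^{-\beta S})$, and $U_z$ and all the $U_{\{z,z'\}}$ solve the same equations near $z$. Taylor's formula gives the claim there too.

Therefore $U_Z-\bar U=O(e^{-(1+\sigma/4)S})$. Now $g_Z(x)$ is a smooth local function of $U_Z$, and it is linear away from the patches. The same Taylor expansion gives \eqref{Eq:Cluster} with $\delta=\sigma/4$.\qed

\section{The interaction of two patches}\label{Se:Pair}
Let $\zeta:=\int g_z$ be the profit of one patch. It vanishes at $c=c_*$, and its derivative in $c$ is $-\int h_{\{z\}}$, because $\eta=c$ on the circle. So $\zeta>0$ for $c<c_*$, and $\zeta\to0$ as $c\to c_*$. Define
\[R_0:=\log(1/\zeta),\qquad V(|z-z'|):=-\int g_{zz'} .\]

\begin{proposition}\label{Pr:Pair}
There is $A=A(c)\asymp1$ such that $V^{(k)}(r)\sim(-1)^kA\sqrt r\,e^{-r}$ as $r\to\infty$, for $k=0,1,2$, uniformly in $c$. For $c<c_*$ close to $c_*$, the centres of any ground state are $R_0$-separated.
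\end{proposition}

\begin{proof}[Proof of Proposition \ref{Pr:Pair}]
By \eqref{Eq:Two}, two patches at distance $r$ are within $O(e^{-\beta r})$ of the disc of Step 2. While we deform them into these discs, $\eta-c=O(e^{-\beta r})$ on their boundaries, so the profit changes by $O(e^{-2\beta r})$. It is thus enough to compute with two discs.

Let $(h_i,v_i,w_i)$, $i=1,2$, be the two translates of the one-patch solution $(h_0,v_0,w_0)$, and let $u:=\theta-1-v_1-v_2$. By \eqref{Eq:Inter},
\[\int u=\int p\,(h_1v_2+h_2v_1-2v_1v_2+u^2).\]
The maximum principle of Lemma \ref{Le:Basic} shows that $u$ and $p-1-w_1-w_2$ obey the bound \eqref{Eq:Two}. We may assume $\beta>7/8$. Hence
\[V=2v_0*v_0+2v_0*f_2+O(e^{-3r/2}),\qquad f_2:=2v_0w_0-h_0(1+w_0).\]
Moreover $v_0=G*f_1$, where $G:=\frac1{2\pi}K_0(|\cdot|)$ and $f_1:=h_0(1+v_0)-v_0^2$. Both $f_1$ and $f_2$ are radial and $O(e^{-2\beta|x|})$.

For radial $f=O(e^{-7|x|/4})$ and $k$ near $1$, the radial Green formula gives
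\[K_0(k|\cdot|)*f=\Big(\int fe^{kx_1}\Big)K_0(kr)+O(e^{-3r/2}),\]
and this expansion may be differentiated in $k$. Since $G*G=\frac1{4\pi}rK_1(r)=-\frac1{4\pi}\partial_kK_0(kr)|_{k=1}$, we obtain, for a bounded constant $B$,
\[V(r)=\frac{\alpha^2}{2\pi}\,rK_1(r)+BK_0(r)+O(e^{-3r/2}),\qquad\alpha:=\int f_1e^{x_1}.\]
If $\alpha=0$, then $v_0=O(e^{-3r/2})$. This is impossible: $v_0>0$ solves $\Delta v_0=(1+o(1))v_0$ at infinity, so $v_0\gtrsim e^{-5r/4}$ by comparison. As $\alpha$ is continuous in $c$, we get $\alpha^2\asymp1$. By Theorem \ref{Th:Red} (2), \eqref{Eq:Two} and interpolation, all derivatives of $V$ are bounded. A second interpolation allows us to differentiate the expansion twice, with error $O(e^{-5r/4})$. This proves the first claim.

Let $h_Z$ be a ground state and let $S<\infty$ be the infimum of the distances in $Z$. Choose $z\in Z$ with a neighbour at distance at most $S+1$. The control $h_{Z\setminus\{z\}}$ differs from $h_Z$ by an integrable function. By Theorem \ref{Th:Red} (3) and (4),
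\[0\le\int\big(g_Z-g_{Z\setminus\{z\}}\big)\le\zeta-V(S+1)+CS^2e^{-(1+\delta)S}.\]
As $S$ is large, this implies $e^{-S}\le\zeta$.
\end{proof}

\part{Crystallisation}\label{Pa:Crystal}

\section*{Plan of the part}
Section \ref{Se:Points} solves the problem for periodic configurations of points, and Section \ref{Se:End} deduces the main theorems. Here $c<c_*$, and $o(1)$ refers to $c\to c_*$. The letter $\gamma$ denotes small positive constants.

\section{The optimal configuration of points}\label{Se:Points}
\subsection{Main result}
For $t\ge R_0$, the mean of $g_{t\A}$ is $\frac2{\sqrt3t^2}\big(\zeta-(3+o(1))V(t)\big)$. It is negative when $t-R_0$ stays bounded, it is equivalent to $2\zeta/(\sqrt3R_0^2)$ at $t=R_0+\log R_0$, and it tends to $0$ as $t\to\infty$. So it attains its maximum $P$ at some $R$, and
\begin{equation}\label{Eq:R}
R-R_0\to\infty,\qquad R\sim R_0,\qquad P\sim\frac{2e^{-R_0}}{\sqrt3R^2}.
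\end{equation}

Let $Z\ne\emptyset$ be periodic and $R_0$-separated, with period cell $\T$. Sums over $z$ run over one period. Let $C_z$ be the Voronoi cell of $z$ and $n_z$ its number of sides. Fix a small $\e_2>0$. We call $z$ \emph{good} if $n_z=6$ and its six Voronoi neighbours are within $\e_2R$ of the vertices of a regular hexagon with centre $z$ and circumradius $R$. By separation, no other point of $Z$ is then within distance $1.4R$ of $z$.

For good $z$, let $l_1,\dots,l_6$ be the distances to the neighbours and $\alpha_1,\dots,\alpha_6$ the angles between consecutive ones. Set
\[s_z:=\frac16\sum_k(l_k-R),\qquad D_z:=\sum_k(l_k-R)^2+R^2\sum_k\Big(\alpha_k-\frac\pi3\Big)^2 .\]
For the other points, set $s_z:=0$ and $D_z:=|C_z|\gtrsim R^2$. All the $D_z$ vanish if and only if $Z$ is an isometric copy of $R\A$.

\begin{theorem}\label{Th:Points}
For $c<c_*$ close to $c_*$ and every such $Z$,
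\[\int_\T g_Z\le P|\T|-\gamma P\sum_zD_z .\]
\end{theorem}

The function $n\mapsto n\tan(\pi/n)$ is decreasing and strictly convex on $[3;\infty)$. Let $-\beta_6$ be its derivative at $6$, and define
\begin{align*}
M_z&:=P|C_z|+\frac{\beta_6}4PR_0^2(n_z-6)+\frac12\sum_{0<|z'-z|\le1.4R}V(|z-z'|),\\
Q_z&:=\frac12\sum_{|z'-z|>1.4R}V(|z-z'|)-\int_{C_z}e_Z .
\end{align*}
Euler's formula gives $\sum_z(n_z-6)\le0$. So by \eqref{Eq:Cluster},
\begin{equation}\label{Eq:Cells}
P|\T|-\int_\T g_Z\ge\sum_z(M_z+Q_z-\zeta).
\end{equation}
For $t$ near $R$, let $M(t)=\frac{\sqrt3}2Pt^2+3V(t)$ and $Q(t)$ be the values of $M_z$ and $Q_z$ for $Z=t\A$. By the definition of $P$, $M+Q-\zeta\ge0$, with equality at $R$.

\begin{lemma}\label{Le:Many}
The function $Q$ is differentiable near $R$. For some $\delta'>0$ and $\epsilon:=e^{-(1+\delta')R_0}$, we have $|Q'(R)|\lesssim\epsilon$ and
\[\Big|\sum_z\big(Q_z-Q(R)-Q'(R)s_z\big)\Big|\lesssim R^2\epsilon\sum_zD_z .\]
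\end{lemma}

\begin{lemma}\label{Le:Cell}
If $\e_2$ is small enough, then $M_z-M(R)-M'(R)s_z\ge\gamma PD_z$ for all $z$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Th:Points}]
We have $M(R)+Q(R)=\zeta$ and $M'(R)+Q'(R)=0$. Insert the two lemmas in \eqref{Eq:Cells} and note that $R^2\epsilon=o(P)$ by \eqref{Eq:R}.
\end{proof}

\subsection{The many-body terms}
\begin{proof}[Proof of Lemma \ref{Le:Many}]
\emph{Step 1: decomposition into shells.} Let $\A_n$ be the set of points of $\A$ at graph distance at most $n$ from $0$. Consider configurations $y=(y_k)_{k\in\A_n}$ that satisfy $|y_k-Rk|\le2$ after an isometry. They are $R_0$-separated by \eqref{Eq:R}. For $n\ge1$, let $Q^n(y)$ be the value of $Q_{y_0}$ for this finite configuration. Set $Q^0:=0$ and $q^n:=Q^n-Q^{n-1}$.

By Theorem \ref{Th:Red} (3) and (4), $|q^n|\lesssim R^2\min(e^{-(1+\delta)R_0},e^{-\sigma(n/2-2)R})$. The Voronoi cell of $y_0$ depends smoothly on $y$. So by Theorem \ref{Th:Red} (2), the derivatives of $q^n$ of order $k$ are at most $C_kn^4R^2$. By interpolation with a large $k$, there is $\delta'>0$ such that
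\begin{equation}\label{Eq:qn}
|q^n|+\|Dq^n\|+\|D^2q^n\|\lesssim\epsilon_n:=\epsilon e^{-n},
\end{equation}
for the $\ell^\infty$ norm on displacements. In particular $Q(t)=\sum_nq^n(t\A_n)$ is differentiable and $|Q'(R)|\lesssim\epsilon$.

\emph{Step 2: local charts.} Let $D_z^n$ be the sum of the $D_{z'}$ over $z'\in Z\cap\B(z;4nR)$. Then $\sum_zD_z^n\lesssim n^2\sum_zD_z$. Call $z$ \emph{$n$-regular} if $D_z^n\le\gamma_0n^{-4}$, where $\gamma_0$ is a small constant. All points in this ball are then good. Move from $z$ along a chain of at most $3n$ neighbours. At each step the best-fitting regular hexagon turns by $O(\sqrt{D_z^n}/R)$. We thus find an isometry $T$ and points $y_k\in Z$, with $y_0=z$, such that
\begin{equation}\label{Eq:Chart}
|y_k-T(Rk)|\le Cn^2\sqrt{D_z^n}\le1\qquad(k\in\A_{3n}).
\end{equation}
By separation, $y_k$ does not depend on the chain, and $Z$ has no other point in $\B(z;2nR)$. By locality, $|Q_z-Q^n(y)|\lesssim\epsilon_n$.

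If $z$ is not $n$-regular, then $1\lesssim n^4D_z^n$. If it is not $1$-regular, then $|Q_z|\lesssim\epsilon|C_z|\lesssim R^2\epsilon D_z^1$. Summing over $z$, we get
\begin{equation}\label{Eq:Shells}
\sum_z\big(Q_z-Q(R)\big)=\sum_{n\ge1}\ \sum_{z\ n\text{-regular}}\big(q^n(y)-q^n(R\A_n)\big)+O\Big(R^2\epsilon\sum_zD_z\Big).
\end{equation}

\emph{Step 3: the linear terms.} For an edge $e$ of $\A_n$, let $l_e(y)$ be its length in $y$. The triangulated hexagon $\A_n$ is infinitesimally rigid: proceeding triangle by triangle, any displacement $\xi$ is within $Cn^2\max_e|Dl_e[\xi]|$ of an infinitesimal rigid motion. The differential $Dq^n(R\A_n)$ vanishes on such motions. By the Hahn--Banach theorem,
\[Dq^n(R\A_n)=\sum_et^n_e\,Dl_e(R\A_n),\qquad\sum_e|t^n_e|\lesssim n^2\epsilon_n .\]
By averaging, we may assume that $t^n$ is invariant under the symmetries of $\A_n$. Testing on a dilation gives $t_n:=\sum_et^n_e=\frac d{dt}q^n(t\A_n)|_{t=R}$, so that $\sum_nt_n=Q'(R)$. For $n$-regular $z$, \eqref{Eq:qn}, \eqref{Eq:Chart} and Taylor's formula give
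\[q^n(y)-q^n(R\A_n)=\sum_et^n_e\big(l_e(y)-R\big)+O(n^6\epsilon_nD_z^n).\]

Sum this over the $n$-regular points, and compare with $t_n\sum_zs_z$. Both linear expressions are combinations of the elongations $|z'-z''|-R$, where $z'$ is good and $z''$ is one of its neighbours. Suppose that all points of $Z$ within $2nR$ of such a pair are $n$-regular. The coefficient of the pair in the first expression is then the sum of the $t_e^n$ over the edges of one direction. By symmetry this is $t_n/3$, which is also its coefficient in $t_n\sum_zs_z$.

The number of the remaining pairs is at most $Cn^2\#\{z\text{ not }n\text{-regular}\}\lesssim n^8\sum_zD_z$. Each of them contributes $O(n^4\epsilon_nR)$. Hence
\[\sum_{z\ n\text{-regular}}\big(q^n(y)-q^n(R\A_n)\big)=t_n\sum_zs_z+O\Big(n^{12}\epsilon_nR\sum_zD_z\Big).\]
Summing over $n$ in \eqref{Eq:Shells} concludes the proof.
\end{proof}

\subsection{The cell inequality}
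\begin{proof}[Proof of Lemma \ref{Le:Cell}]
The relation $M'(R)=-Q'(R)=O(\epsilon)$ and Proposition \ref{Pr:Pair} give $V(R)\asymp PR$. In particular $M(R)\sim\frac{\sqrt3}2PR_0^2$.

Suppose first that $z$ is not good. The cell $C_z$ is a convex polygon containing $\B(z;R_0/2)$. Hence $|C_z|\ge\frac14R_0^2n_z\tan(\pi/n_z)$, with equality only for the circumscribed regular polygon \cite{FT}. We use strict convexity in $n$ if $n_z\ne6$, and compactness if $n_z=6$, to obtain
\[|C_z|+\frac{\beta_6}4R_0^2(n_z-6)-\frac{\sqrt3}2R_0^2\ge\gamma R_0^2,\]
with $\gamma$ depending on $\e_2$. The left-hand side is also at least $|C_z|-CR_0^2$, so it is at least $\gamma|C_z|$ for a smaller $\gamma$. As $V\ge0$, the claim follows.

Suppose now that $z$ is good. Then $|C_z|/R^2$ is a fixed smooth function of $(l_k/R,\alpha_k)_k$. It equals $\frac14\sum\tan(\alpha_k/2)$ when all $l_k=R$, and this is strictly convex in the angles. By symmetry, Taylor's formula and Young's inequality,
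\[|C_z|\ge\frac{\sqrt3}2R^2+\sqrt3Rs_z+\gamma R^2\sum_k\Big(\alpha_k-\frac\pi3\Big)^2-C\sum_k(l_k-R)^2,\]
with absolute constants. Let $u:=l_k-R$, so that $|u|\le\e_2R$. By Proposition \ref{Pr:Pair},
\[V(R+u)-V(R)-V'(R)u\gtrsim V(R)\min(u^2,|u|)\gtrsim\frac{Pu^2}{\e_2}.\]
For small $\e_2$, this absorbs the negative term.
\end{proof}

\section{Proofs of the main theorems}\label{Se:End}
The price $c<c_*$ is now fixed, close to $c_*$, and constants may depend on it.

\begin{proof}[Proof of Theorem \ref{Th:Pen}]
Set $h^c:=h_{R\A}$; its mean profit is $P$. Let $h=h_Z$ be a ground state and let $\square_T$ be any square of side $T$. We may replace $h$ in $\square_T$ by any control $k$. By \eqref{Eq:Local},
\[\int_{\square_T}(\theta_k-1-ck)\le\int_{\square_T}g_Z+CT .\]
Keep the points of $Z\cap\square_T$ at distance at least $R_0$ from $\partial\square_T$, and repeat them periodically. By Proposition \ref{Pr:Pair}, this gives an $R_0$-separated set $Z_T$. By locality, $\int_{\square_T}g_Z=\int_{\square_T}g_{Z_T}+O(T)$. The choice $k=h^c$ shows that $Z_T\ne\emptyset$ for large $T$. Theorem \ref{Th:Points} then gives, for every control $k$,
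\begin{equation}\label{Eq:Final}
\int_{\square_T}(\theta_k-1-ck)\le PT^2-\gamma P\sum_{z\in Z_T\cap\square_T}D_z+CT .
\end{equation}
Letting $T\to\infty$, no periodic control has mean profit larger than $P$.

A periodic control with mean profit $P$ is a ground state. Otherwise we could repeat a profitable local modification along a sparse sublattice of its periods, and by \eqref{Eq:Local} the mean profit would exceed $P$. So this control is $h_Z$ for a periodic $R_0$-separated $Z$. By Theorem \ref{Th:Points}, $Z$ is an isometric copy of $R\A$.

In particular the maximiser $R$ is unique, so it is continuous in $c$, and so is the mean of $h^c$. The statements on $F$ follow from Theorem \ref{Th:Red}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Main}]
The mean of $h^c$ is positive, continuous in $c$, and tends to $0$ as $c\to c_*$. For $m_0$ close to $\kappa$, we can therefore choose $c$ so that this mean is $m_0/\kappa-1$, with $c\to c_*$ as $m_0\to\kappa$. Among controls with this mean, the mean profit and the mean population differ by a constant. The result follows from Theorems \ref{Th:Pen} and \ref{Th:Critical}.
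\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Domain}]
In case (1) the crystal is admissible, so the maximum is $\Lambda$ and Theorem \ref{Th:Main} (2) applies. For a rectangle, we extend controls by even reflection. The crystal is symmetric about the lines $x_1\in\frac d2\mathbb Z$ and $x_2\in\frac{\sqrt3d}2\mathbb Z$, so it is such an extension.

For (2), let $\Omega_\mu:=\sqrt{\kappa/\mu}\,\Omega$ and let $h_\mu$ be the rescaled optimiser. The proof of \eqref{Eq:Local} also compares the Neumann state with a state in $\R^2$, at points far from $\partial\Omega_\mu$. Cutting $\Omega_\mu$ into large squares and using \eqref{Eq:Final}, we see that every control has profit at most $(P+o(1))|\Omega_\mu|$ as $\mu\to0$. The restriction of $h^c$, with its mass corrected in a disc of area $o(|\Omega_\mu|)$, is admissible and has profit $(P+o(1))|\Omega_\mu|$. This gives the limit $\Lambda$. It also shows that $h_\mu$ maximises the profit among all controls, up to $o(|\Omega_\mu|)$.

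Fix $T,\e>0$. Consider the points $x$ such that some modification of $h_\mu$ in $\B(x;T)$ gains more than $\e$. They form a set of measure $o(|\Omega_\mu|)$. Otherwise we could select a number of them proportional to $|\Omega_\mu|$, far from one another and from the boundary. By \eqref{Eq:Local}, performing all these modifications would gain at least $\e/2$ for each, which is impossible. By a diagonal argument, there are sets of measure $o(|\Omega_\mu|)$ such that, for $x_\mu$ outside them, every weak-$*$ limit of $h_\mu(x_\mu+\cdot)$ is a ground state $h_Z$. As $h_Z$ is bang-bang, the convergence holds in $L^1_{\mathrm{loc}}$.

For every ground state, \eqref{Eq:Final} with $k=h^c$ gives $\sum D_z\le CT$ in $\square_T$. Recall that $D_z=|C_z|$ when $z$ is not good. Fix $t,\e>0$. By \eqref{Eq:Chart} and Theorem \ref{Th:Red} (2) and (4), $h_Z$ is within $\e$ of an isometric copy of $h^c$ in $L^1(\B(x;t))$, for all $x\in\square_T$ outside a set of area $C_{t,\e}T$. We average over the position of the square in $\Omega_\mu$, and let successively $\mu\to0$, $T\to\infty$ and $\e\to0$.
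\end{proof}

\appendix
\part*{Appendix}
\section{Proof of Lemma \ref{Le:Radial}}\label{Ap:Radial}
We use the scaling of Part \ref{Pa:Critical}. Here $\sigma$ denotes small absolute constants. Let $b=\one_{\B_\rho}$, with $a=\pi\rho^2\in[3\pi/\lambda;5\pi/\lambda]$. The critical radius $\ell=\ell(0)$ is explicit:
\begin{equation}\label{Eq:ell}
\log\ell=\log\rho+\frac{J_0(\rho)}{\rho J_1(\rho)}=\frac{2\pi}a+\frac12\log a+\mathsf f(a),
\end{equation}
where $\mathsf f$ is analytic near $0$. In particular $L^{1/3}\le\ell\le L^{7/10}$.

\emph{Step 1: expansion of $j$.} Let $U$ be a positive radial solution of $\Delta U=U^2$ in $\R^2\setminus\{0\}$ with a logarithmic singularity. It is obtained as the increasing limit of the Dirichlet solutions of $-\Delta U+U^2=\delta_0$ in large discs (see \cite{Veron}). Write $U_s:=s^{-2}U(\cdot/s)$. After replacing $U$ with some $U_s$, there is $\gamma>0$ such that $U=-\gamma\log r+O(r)$ and $r\partial_rU=-\gamma+O(r)$ near $0$. Comparison, as in Lemma \ref{Le:Lower}, gives $4r^{-2}(1-Cr^{-\sigma})\le U\le4r^{-2}$. Hence $|r\partial_rU|\lesssim U$ and
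\[\int_{\B_T}U=8\pi\log T+C_U+O(T^{-\sigma}).\]

By Lemma \ref{Le:Upper} and Harnack's inequality, $\theta\lesssim\ell^{-4/3}$ in $\B_1$. The radial equation in $\B_\rho$ then gives, at $r=\rho$,
\[-\frac{r\partial_r\theta}\theta=\frac1{\log(\ell/\rho)}+O(L^{-\sigma}),\qquad\text{while}\qquad-\frac{r\partial_rU_s}{U_s}=\frac1{\log(s/\rho)}+O(1/s).\]
Outside $\B_\rho$, $U_s$ is a subsolution and $U_s+\tau$ is a supersolution. Let $s_\pm:=\ell(1\pm L^{-\sigma/2})$. At $r=\rho$, the ratios $U_{s_+}/\theta$ and $\theta/(U_{s_-}+\tau)$ are strictly increasing. They tend to $0$ and $1$ at infinity, and they have no interior maximum larger than $1$. So $U_{s_+}\le\theta\le U_{s_-}+\tau$, and
\[v:=\theta-\tau=\big(1+O(L^{-\sigma})\big)U_\ell\qquad\text{for }\rho\le r\le L^{4/5}.\]

At $r=L^{4/5}$ this gives $r^2v=4+O(L^{-\sigma})$. Beyond this radius $\Delta v=\tau v+v^2$. By comparison, the functions $v$ corresponding to two values of $a$ have ratio $1+O(L^{-\sigma})$ there. Their integrals are $O(\lambda)$, because $v\le4r^{-2}$, and $v\lesssim\tau e^{-r/2L}$ for $r\ge L$. Thus, for a constant $C_L$ independent of $a$,
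\begin{equation}\label{Eq:j}
j(a)=C_L-8\pi\log\ell+O(L^{-\sigma}).
\end{equation}

\emph{Step 2: the bound $|j'''|\le\lambda^C$.} Let $\mathcal L:=-\Delta+2\theta-\tau-b$, so that $\mathcal L\theta=\theta^2$. Write $\mathcal L^{-1}(b\theta)=\theta z$. Then $z\ge0$ is radial and
\[-\operatorname{div}(\theta^2\n z)+\theta^3z=b\theta^2 .\]
By Step 1, $\ell^{-2}\lesssim\theta\lesssim\lambda\ell^{-2}$ in $\B_\ell$. The identity $\int\theta^3z=\int b\theta^2$ gives a radius in $[\ell/2;\ell]$ at which $z\lesssim\lambda^2$. Moreover $-2\pi r\theta^2\partial_rz\le\int_{\B_r}b\theta^2$. So $z\lesssim\lambda^3$ in $\B_{\ell/2}$, and then everywhere by the maximum principle. Therefore
\begin{equation}\label{Eq:Resolvent}
|f|\le\theta(b+\theta)\quad\Longrightarrow\quad|\mathcal L^{-1}f|\lesssim\lambda^3\theta .
\end{equation}

Let $\theta_t$ solve $-\Delta\theta_t=t\theta_t(\tau+b-\theta_t)$. By scaling, $j(ta)=t\int(\theta_t-\tau)$. The derivatives $\theta^{(k)}$ in $t$ at $t=1$ solve $\mathcal L\theta^{(k)}=f_k$. Here $f_1=\theta(b-v)$. For $k\ge2$, $f_k$ is a combination of $(\tau+b-2\theta)\theta^{(k-1)}$ and of products $\theta^{(i)}\theta^{(i')}$ with $1\le i,i'<k$. By \eqref{Eq:Resolvent} and induction, $|\theta^{(k)}|\le\lambda^C\theta$ for $k\le3$. For $r\ge L$, the barrier $e^{-r/2L}$ gives inductively $|\theta^{(k)}|\le\lambda^C\tau e^{-r/2L}$. Hence $\int|\theta^{(k)}|\le\lambda^C$ and $|j'''|\le\lambda^C$.

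\emph{Step 3: conclusion.} Since $\log L\sim\lambda$, interpolation shows that the second derivative of the remainder in \eqref{Eq:j} is $o(1)$. By \eqref{Eq:ell}, $j''(a)\sim-32\pi^2/a^3<0$.\qed

\end{document}
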